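# Poisson boundaries of affine and linear groups over arbitrary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brofferio identified the Poisson boundary of a finitely generated group of rational affinities with a product of real and $p$-adic fields. Brofferio and Schapira extended this to $GL_d(\mathbb Q)$. We remove the restriction on the field. For every finitely generated linear group and every measure with finite first moment, the Lyapunov flags at all absolute values give the Poisson boundary of the quotient by a virtually solvable normal subgroup. They give the whole boundary for every completely reducible group, and for every affine group with a non-zero drift. Over global fields we also prove Brofferio's theorem for measures of finite entropy, with a convergence hypothesis in place of the first moment.

## 1. Introduction

Throughout, $\mu$ is a probability measure on a countable group and $\Gamma$ is the group generated by its support. The increments $g_1,g_2,\dots$ are independent with law $\mu$, and $R_n=g_1\cdots g_n$. A random variable *realises the Poisson boundary* if it generates the tail $\sigma$-field of $(R_n)$ modulo null sets. For affine maps $g_n:x\mapsto a_nx+b_n$ we write
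$$R_n=(A_n,Z_n),\qquad A_n=a_1\cdots a_n,\qquad Z_n=\sum_{k\le n}A_{k-1}b_k .$$

### Known results

Brofferio [B1] considered measures with finite first moment on finitely generated subgroups of $\mathrm{Aff}(\mathbb Q)$. She proved that the Poisson boundary is the product of the fields $\mathbb Q_p$, $p\le\infty$, for which $\mathbb E\log|a_1|_p<0$. The dyadic case is due to Kaimanovich [K2].

Under a first moment condition, her theorem was extended to $\mathrm{Aff}(\mathbb Q)$ [B2], to triangular groups over number fields [S], and to $GL_d(\mathbb Q)$ [BS]. In [BS] the boundary is a product of flag varieties, and the authors note that their method adapts to number fields. Discrete subgroups of semisimple Lie groups were treated by Ledrappier and Kaimanovich [L, K3]. For the Zariski dense ones, finite entropy is now known to suffice [CFFT2].

These proofs rely on discreteness in a locally compact group, or on balls having at most exponential cardinality. Neither is available for general transcendental entries: $\mathbb Z[t]$ has about $e^{T^2}$ elements of degree at most $T$ with coefficients at most $e^T$. Particular groups have been handled through their geometry, notably wreath products [LP, FS] and acylindrically hyperbolic groups [MT, CFFT1]. Erschler and Frisch [EF] study when the boundary of an amenable linear group is trivial. To our knowledge, no general identification over arbitrary fields was known.

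### New results

Let $v$ be an absolute value on a countable field $K$, with completion $K_v$. Archimedean absolute values are always those induced by embeddings in $\mathbb C$. Give $K_v^d$ the Euclidean or Hermitian norm if $v$ is archimedean, and the maximum norm otherwise. Put
$$\ell_v(g)=\log\max(\|g\|_v,\|g^{-1}\|_v).$$
If $\mathbb E\ell_v(g_1)<\infty$, the Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$ at $v$ are defined by $\lambda_1+\dots+\lambda_j=\lim\frac1n\log\|\wedge^jR_n\|_v$. The *Lyapunov flag* $\xi_v$ is the random flag formed by the subspaces
$$\{u\in K_v^d:\ \limsup_n\tfrac1n\log\|R_n^{-1}u\|_v\le-\lambda_i\},\qquad 1\le i\le d. \tag{1}$$

Every finitely generated linear group is defined over a finitely generated field, so the next theorem applies to all of them.

**Theorem A.** *Let $K$ be a finitely generated field. Suppose that $\Gamma\le GL_d(K)$ is finitely generated and that $\mu$ has finite first moment for a word metric. Let $\xi=(\xi_v)_v$, where $v$ runs over all absolute values of $K$, and let*
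$$N=\{\gamma\in\Gamma:\ \text{for every }v,\ \gamma\xi_v=\xi_v\text{ a.s.}\}.$$

1. *$N$ is a virtually solvable normal subgroup, and $\xi$ realises the Poisson boundary of the projected walk on $\Gamma/N$.*
2. *If $N$ contains no non-trivial unipotent normal subgroup of $\Gamma$, then $\xi$ realises the Poisson boundary of $(\Gamma,\mu)$. This holds in particular if $\Gamma$ acts completely reducibly on $K^d$, or has no non-trivial abelian normal subgroup.*

*Countably many $v$ suffice. In positive characteristic, finitely many suffice.*

Part 2 covers, for example, every finitely generated Zariski dense subgroup of $SL_d(\mathbb C)$, discrete or not. For affine groups, Brofferio's description holds over every field.

**Theorem B.** *Let $K$ be a finitely generated field. Let $\mu$ be supported on a finitely generated subgroup of $\mathrm{Aff}(K)$, with finite first moment there. Put $\phi_v=\mathbb E\log|a_1|_v$, and suppose $\phi_v\ne0$ for some absolute value $v$. Then $\prod_{v:\phi_v<0}K_v$ carries a unique stationary probability measure, and with this measure it is the Poisson boundary.*

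Neither the drift hypothesis in Theorem B nor the hypothesis in Theorem A(2) can be deleted. The maps $x\mapsto x+1$ and $x\mapsto t_ix$, $i=1,2,3$, over $\mathbb Q(t_1,t_2,t_3)$ generate $\mathbb Z\wr\mathbb Z^3$. For simple random walk all drifts vanish and all flags are trivial, but the Poisson boundary is non-trivial [KV].

Sometimes a single absolute value suffices, although the group is not discrete for it.

**Corollary C.** *Let $\Gamma=SL_d(\mathbb Z[t_1,\dots,t_q])$ with $d\ge2$ and $q\ge1$. Suppose that $\mu$ has finite entropy and that the entries of $g_1$ have finite mean degree. Then the Lyapunov flag for the absolute value $|x|_\infty=e^{\deg x}$ realises the Poisson boundary.*

The last result is new already for $K=\mathbb Q$. For a global field, let $\tau_v$ be the usual weights in the product formula $\sum_v\tau_v\log|x|_v=0$.

**Theorem D.** *Let $K$ be a global field and let $\mu$ be a measure of finite entropy on $\mathrm{Aff}(K)$. Let $\Sigma$ be a set of places, and assume:*

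*(a) for $v\in\Sigma$, the sequence $Z_n$ converges a.s. in $K_v$;*

*(b) for $v\notin\Sigma$, $\liminf\frac1n\log|A_n|_v\ge0$ a.s.;*

*(c) $\sum_{v\notin S}\tau_v\,\mathbb E\log^+|a_1^{-1}|_v<\infty$ for some finite set $S$.*

*Then $\prod_{v\in\Sigma}K_v$, with the law of $\lim Z_n$, is the Poisson boundary.*

Condition (c) is automatic on finitely generated subgroups, so no moment is assumed there. With a first moment, (a)–(c) hold for $\Sigma=\{v:\phi_v<0\}$, and we recover the identifications of [B1, B2]. Section 7 shows that one cannot simply take $\Sigma$ to be the set of places of convergence and drop (b).

**Method.** The main new step is Proposition 5, which replaces counting. It says that a vector whose height stays small along a long stretch of the walk lies in a fixed invariant subspace with zero Lyapunov exponents. It plays the role that weak proper discontinuity plays in [MT]. We combine it with the technique of revealing a small part of the path, used in [LP, CFFT1, FS].

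## 2. Entropy

Let $\theta$ be the shift on sequences of increments. A function $\xi$ of the increments, with values in a standard Borel $\Gamma$-space, is *equivariant* if $\xi=g_1\cdot(\xi\circ\theta)$ a.s. We also apply this to uncountable families. This is harmless, because on a standard probability space some countable subfamily generates the same $\sigma$-field modulo null sets.

**Kaimanovich's criterion** [K3, §4]. *If $H(\mu)<\infty$ and $\xi$ is equivariant, then $\lim\frac1nH(R_n\mid\xi)$ exists. It is zero if and only if $\xi$ realises the Poisson boundary.*

We use the following form of Fano's inequality.

**Lemma 1.** *Let $H(\mu)<\infty$ and let $X_n$ be a function of $g_1,\dots,g_n$. Let $L_n$ be a random set with at most $M_n$ elements, measurable for a $\sigma$-field $\mathcal G_n$. If $\mathbb P(X_n\in L_n)\to1$, then $H(X_n\mid\mathcal G_n)\le\log M_n+o(n)$.*

*Proof.* Let $E=\{X_n\notin L_n\}$. Condition on $1_E$, and apply Gibbs' inequality to the law of $(g_1,\dots,g_n)$ given $E$. This gives
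$$H(X_n\mid\mathcal G_n)\le\log2+\log M_n+\sum_{i\le n}\mathbb E\big[-1_E\log\mu(g_i)\big].$$
The sum is $o(n)$ by uniform integrability. ∎

## 3. Lyapunov flags

We need the geometric form of Oseledets' theorem. Our completions need not be locally compact, so we include the classical argument in the non-archimedean case (compare [R, BS]).

**Lemma 2.** *Suppose $\mathbb E\ell_v(g_1)<\infty$. Almost surely there are $b\in GL_d(K_v)$ and diagonal matrices $D_n$ such that*
$$|(D_n)_{ii}|_v=e^{n\lambda_i+o(n)}\qquad\text{and}\qquad \ell_v(R_n^{-1}bD_n)=o(n).$$

*Proof.* For $K_v=\mathbb R$ or $\mathbb C$ this is the theorem of [K1]; see also [BS, §3].

Otherwise, let $\mathcal O$ be the valuation ring of $K_v$. Gaussian elimination gives $R_n=k_nD_nk_n'$ with $k_n,k'_n\in GL_d(\mathcal O)$ and $D_n$ diagonal, with entries of non-increasing absolute value. By Kingman's theorem these entries have the stated size.

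Put $u_n=k_n^{-1}k_{n+1}$. Then $\|D_n^{-1}u_nD_{n+1}\|_v=\|g_{n+1}\|_v=e^{o(n)}$. Fix $\varepsilon>0$ smaller than every non-zero gap between exponents. For large $n$ and all $m\ge n$, the matrix $u=u_m$ satisfies
$$u\in GL_d(\mathcal O),\qquad |u_{ij}|_v\le e^{n(\lambda_i-\lambda_j+\varepsilon)}\quad\text{whenever }\lambda_i<\lambda_j. \tag{2}$$

In any product of matrices satisfying (2), the $(i,j)$ entry has absolute value at most $e^{n(\lambda_i-\lambda_j+d\varepsilon)}$. Indeed, the entry is a sum over paths of indices from $i$ to $j$. Along a path, $\lambda$ reaches a new maximum at fewer than $d$ steps, and the total rise at those steps is at least $\lambda_j-\lambda_i$. The other steps contribute factors of absolute value at most $1$. The ultrametric inequality gives the bound.

Let $p_m$ be $u_m$ with the entries for which $\lambda_i<\lambda_j$ replaced by $0$. Then $\|u_m-p_m\|_v\to0$. So there is $n_0$ such that $p_m^{\pm1}$ are block triangular elements of $GL_d(\mathcal O)$ for $m\ge n_0$. These matrices satisfy (2) for every $n$.

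Put $y_m=k_mp_{m-1}^{-1}\cdots p_{n_0}^{-1}$. Since $\|y_{m+1}-y_m\|_v=\|u_m-p_m\|_v$, the sequence $y_m$ converges to some $b\in GL_d(\mathcal O)$. The product bound applies to
$$k_n^{-1}y_m=u_n\cdots u_{m-1}\,p_{m-1}^{-1}\cdots p_{n_0}^{-1},$$
and hence to $k_n^{-1}b$. As $\varepsilon$ is arbitrary, $\|D_n^{-1}k_n^{-1}bD_n\|_v\le e^{o(n)}$. The determinant of this matrix has absolute value $1$, so its inverse also has norm at most $e^{o(n)}$. ∎

By (1), $\xi_v$ is the image under $b$ of the coordinate flag determined by the multiplicities of the exponents. It is measurable and equivariant. Moreover, if $(x_n)$ and $(x'_n)$ are left translates of paths satisfying Lemma 2, then
$$(x_n)\text{ and }(x_n')\text{ have the same flag}\iff\ell_v(x_n^{-1}x'_n)=o(n). \tag{3}$$
The implication $\Leftarrow$ follows from (1). For $\Rightarrow$, the matrix $p=b^{-1}b'$ has $p_{ij}=0$ whenever $\lambda_i<\lambda_j$, and so does its inverse. Hence $\ell_v(D_n^{-1}pD'_n)=o(n)$.

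## 4. Heights

A *product formula* on a countable field $K$ is a $\sigma$-finite measure space $(\mathcal M,\tau)$ indexing absolute values of $K$, such that for each $x\neq0$ the function $v\mapsto\log|x|_v$ is integrable and
$$\int\log|x|_v\,d\tau(v)=0 .$$
This is essentially a proper adelic curve in the sense of [CM]. Taking $x=2$ shows that the archimedean $v$ have finite total measure.

For $g\in GL_d(K)$ and $X\in K^d$, put
$$\ell(g)=\int\ell_v(g)\,d\tau,\qquad h(X)=\int\log^+\|X\|_v\,d\tau .$$
Both are finite, and $\ell$ is symmetric and subadditive. Applying the product formula to a non-zero coordinate gives
$$\int\log\|X\|_v\,d\tau\ge0\qquad(X\ne0). \tag{4}$$
For a global field with its usual product formula, we also have the standard count
$$\#\{x\in K:h(x)\le T\}\le e^{C_K(T+1)}. \tag{5}$$

In this section and the next, we fix a product formula and a measure $\mu$ on $GL_d(K)$ with $\mathbb E\ell(g_1)<\infty$. After discarding a null set, $\mathbb E\ell_v(g_1)<\infty$ for every $v\in\mathcal M$.

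**Lemma 3.** *Let $(R_n)$ and $(R'_n)$ be two $\mu$-walks, coupled in any way, the second started from a fixed element of $\Gamma$. Suppose that for almost every $v$ their flags at $v$ agree a.s. Then*
$$\mathbb E\max_{k\le n}\ell(R_k^{-1}R'_k)=o(n).$$

*Proof.* Let $F_n(v)=\frac1n\max_{k\le n}\ell_v(R_k^{-1}R'_k)$. By (3), $F_n(v)\to0$ a.s., for almost every $v$. Also
$$F_n(v)\le\ell_v(R'_0)+\frac1n\sum_{i\le n}\big(\ell_v(g_i)+\ell_v(g'_i)\big).$$
Thus $F_n(v)$ is uniformly integrable and $\mathbb EF_n(v)\to0$. The same bound shows that $\mathbb EF_n(v)\le\ell_v(R_0')+2\,\mathbb E\ell_v(g_1)$, which is $\tau$-integrable. Dominated convergence in $v$ finishes the proof. ∎

Call a finite-dimensional representation $V$ of $\Gamma$ over $K$ *integrable* if $\mathbb E\ell(g_1|_V)<\infty$ in some basis. Its *speeds* are
$$s_v(V)=\lim\tfrac1n\mathbb E\ell_v(R_n|_V),\qquad s(V)=\lim\tfrac1n\mathbb E\ell(R_n|_V)=\int s_v(V)\,d\tau .$$
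By subadditivity the limits are infima. They do not depend on the basis. Call $V$ *neutral* if $s(V)=0$. Subrepresentations, quotients, direct sums and tensor products of neutral representations are neutral. Hence an integrable $V$ has a largest neutral subrepresentation, which we denote by $V_0$.

**Lemma 4.** *If $V$ is integrable, then $s(U)$ takes finitely many values as $U$ ranges over the subrepresentations of $V$.*

*Proof.* We first recall the Furstenberg–Kifer identity [FK]: for subrepresentations $U'\subset U$,
$$s_v(U)=\max\big(s_v(U'),s_v(U/U')\big).$$
The inequality $\ge$ is clear, and both sides vanish if $v$ is trivial. Otherwise, write the action in block triangular form. Rescale the basis of $U'$ so that the off-diagonal block tends to $0$. Dominated convergence gives, for every $n$,
$$s_v(U)\le\tfrac1n\,\mathbb E\max\big(\ell_v(R_n|_{U'}),\ell_v(R_n|_{U/U'})\big).$$
Now let $n\to\infty$ and use the $L^1$ convergence in Kingman's theorem.

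So $s(U)$ depends only on the set of composition factors of $U$. These are among the finitely many composition factors of $V$. ∎

**Proposition 5.** *Let $V=K^D$ be an integrable representation. Let $T=T_n\ge1$, and let $w=w_n$ be integers with $w/T\to\infty$. Then, with probability tending to $1$, every $X\in V$ such that*
$$h(R_k^{-1}X)\le T\qquad\text{for all }0\le k\le w$$
*belongs to $V_0$.*

*Proof.* Define random $K$-subspaces
$$W(i,j)=\operatorname{span}\{X\in V:\ h(R_k^{-1}X)\le T\text{ for all }i\le k\le j\}.$$
They decrease as the interval $[i,j]$ grows. The subspace $R_i^{-1}W(i,i+t)$ depends only on $g_{i+1},\dots,g_{i+t}$ and has the same law as $W(0,t)$. We must show that $\mathbb P(W(0,w)\subset V_0)\to1$.

*Step 1: at some scale, $W$ is almost deterministic.* The function $f(t)=\mathbb E\dim W(0,t)$ is non-increasing, with values in $[0,D]$. Put
$$t_0=\lceil\sqrt{wT}\,\rceil,\qquad J=\lfloor\log_2(w/t_0)\rfloor,\qquad\eta=D/J.$$
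Then $\eta\to0$. By the pigeonhole principle, some $t=2^jt_0$ with $0\le j<J$ satisfies $f(t)-f(2t)\le\eta$. Note that $2t\le w$ and $T/t\to0$.

For $i\in\{0,1,t\}$, the space $W(i,i+t)$ contains $W(0,2t)$ with expected codimension $f(t)-f(2t)$. Therefore
$$\mathbb P\big(W(i,i+t)\ne W(0,2t)\big)\le\eta. \tag{6}$$
In particular, $R_t^{-1}W(0,t)=R_t^{-1}W(t,2t)$ with probability at least $1-2\eta$. These two random subspaces are independent and take countably many values. So the second has an atom of mass at least $1-2\eta$. Thus there is a deterministic subspace $U=U_n$ with
$$\mathbb P\big(W(0,t)=U\big)\ge1-2\eta. \tag{7}$$

*Step 2: $U$ is invariant for large $n$.* By (7) and stationarity, $g_1^{-1}W(1,t+1)=U$ with probability at least $1-2\eta$. By (6), $W(1,t+1)=W(0,t)$ with probability at least $1-2\eta$. Together with (7), this gives $\mathbb P(g_1U=U)\ge1-6\eta$.

Fix a finite set $F\subset\operatorname{supp}\mu$ with the same linear span in $\operatorname{End}V$ as $\operatorname{supp}\mu$. Once $6\eta<\min_{g\in F}\mu(g)$, the space $U$ is invariant under $F$. It is then invariant under $\operatorname{supp}\mu$, and hence under $\Gamma$.

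*Step 3: $U$ is neutral for large $n$.* We may assume $r=\dim U>0$. Let $X_1,\dots,X_r$ be a $K$-basis of $U$, and give $U\otimes K_v$ the norm induced from $K_v^D$. For $u=\sum c_iX_i$, Hadamard's inequality gives
$$|c_i|_v\,\|X_1\wedge\dots\wedge X_r\|_v\le\|u\|_v\prod_{j\ne i}\|X_j\|_v . \tag{8}$$
Let $\ell^U(g)$ be defined like $\ell(g|_U)$, but with the induced norms. It is subadditive and at most $\ell(g|_V)$. By (8), the induced and coordinate norms agree up to a factor whose logarithm is $\tau$-integrable. So $\ell^U$ defines the same speed, and
$$s(U)\le\tfrac1t\,\mathbb E\ell^U(R_t).$$

Let $e_v=1$ for archimedean $v$, and $e_v=0$ otherwise. For $g\in\Gamma$, (8) also gives
$$\|g|_U\|_v\le r^{e_v}\cdot\frac{\prod_j\max(1,\|X_j\|_v)}{\|X_1\wedge\dots\wedge X_r\|_v}\cdot\prod_j\max(1,\|gX_j\|_v).$$
Each of the three factors is at least $1$. Take logarithms, integrate, and apply (4) to $X_1\wedge\dots\wedge X_r$:
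$$\int\log^+\|g|_U\|_v\,d\tau\le C+\sum_jh(X_j)+\sum_jh(gX_j). \tag{9}$$
Here $C$ depends only on $D$ and $\tau$.

On the event $W(0,t)=U$, there is a basis of $U$ with $h(X_j)\le T$ and $h(R_t^{-1}X_j)\le T$. Apply (9) to $R_t^{-1}$ with this basis, and to $R_t$ with the basis $(R_t^{-1}X_j)$. This gives $\ell^U(R_t)\le2C+4DT$ on that event. Hence
$$s(U)\le\frac{2C+4DT}{t}+\mathbb E\Big[1_{\{W(0,t)\ne U\}}\,\frac1t\sum_{i\le t}\ell(g_i|_V)\Big].$$
The right side tends to $0$, by (7) and uniform integrability. By Lemma 4, $s(U_n)=0$ for large $n$.

Thus, for large $n$, we have $W(0,w)\subset W(0,t)=U\subset V_0$ with probability at least $1-2\eta$. ∎

## 5. The boundary attached to a product formula

Let $\Gamma$ act on $M_d(K)=K^{d^2}$ by conjugation. This representation is integrable. Let $\Lambda$ be its largest neutral subrepresentation. After discarding a null set, $s_v(\Lambda)=0$ for all $v\in\mathcal M$.

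The following theorem needs no finite generation.

**Theorem 6.** *Suppose $H(\mu)<\infty$ and $\mathbb E\ell(g_1)<\infty$. Put $\xi=(\xi_v)_{v\in\mathcal M}$ and $N=\Gamma\cap\Lambda$.*

1. *$N$ is a normal subgroup. It consists exactly of the $\gamma\in\Gamma$ such that, for almost every $v$, $\gamma\xi_v=\xi_v$ a.s.*
2. *$\xi$ realises the Poisson boundary of the projected walk $\bar R_n$ on $\Gamma/N$.*

*Proof.* (1) The span of $\Lambda\cdot\Lambda$ is a quotient of $\Lambda\otimes\Lambda$, so it is neutral. Thus $\Lambda$ is a unital subalgebra of $M_d(K)$, invariant under conjugation. Being finite-dimensional, it contains the inverse of each invertible matrix in it. So $N$ is a normal subgroup.

Let $v$ be any absolute value with $\mathbb E\ell_v(g_1)<\infty$. If $s_v(\Lambda)=0$ and $\gamma\in N$, Kingman's theorem gives $\ell_v(R_n^{-1}\gamma R_n)=o(n)$ a.s. So, by (3),
$$s_v(\Lambda)=0\ \Longrightarrow\ N\text{ fixes }\xi_v\text{ a.s.} \tag{10}$$

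Conversely, suppose that $\gamma$ fixes $\xi_v$ a.s. for almost every $v$. Comparing norms gives $h(g)\le\ell(g)+C_0$ for all $g\in GL_d(K)$, with $C_0$ a constant. Lemma 3, applied to $R'_n=\gamma R_n$, provides $T_n=o(n)$ such that $\max_{k\le n}h(R_k^{-1}\gamma R_k)\le T_n$ with probability tending to $1$. Proposition 5 with $w=n$ gives $\gamma\in\Lambda$.

(2) Let $\nu$ be the law of $\xi$. For bounded measurable $\psi$, martingale convergence gives
$$\psi(\xi)=\lim_n\int\psi(R_nx)\,d\nu(x).$$
Since $N$ fixes $\nu$-almost every point, the integral depends only on $\bar R_n$. So $\xi$ is an equivariant function of the projected walk. It remains to prove that $H(\bar R_n\mid\xi)=o(n)$.

Let $R'=(R'_k)$ be a second path which, given $\xi$, is independent of $(R_k)$ and has the same conditional law. It is a $\mu$-walk with the same flags, and
$$H(\bar R_n\mid\xi)=H(\bar R_n\mid R').$$
By Lemma 3 there is $T=T_n\ge1$ with $T=o(n)$ and
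$$\mathbb P\Big(\max_{k\le2n}\ell\big((R'_k)^{-1}R_k\big)\le T\Big)\to1. \tag{11}$$
Put $w=\lceil\sqrt{nT}\,\rceil$, so that $w=o(n)$ and $w/T\to\infty$. We reveal the increments $Y=(g_{n+1},\dots,g_{n+w})$. Write $y_k=g_{n+1}\cdots g_{n+k}$, and consider the set of candidates
$$\mathcal C_n=\{x\in\Gamma:\ \ell\big((R'_{n+k})^{-1}xy_k\big)\le T\text{ for all }0\le k\le w\}.$$
It is determined by $(R',Y)$. By (11), it contains $R_n$ with probability tending to $1$.

If $x,x'\in\mathcal C_n$ and $\gamma=x^{-1}x'$, then symmetry and subadditivity of $\ell$ give
$$h(y_k^{-1}\gamma y_k)\le2T+C_0\qquad(0\le k\le w).$$
Apply Proposition 5 to the walk $(y_k)$. With probability tending to $1$, all such $\gamma$ lie in $\Gamma\cap\Lambda=N$, so that $\mathcal C_n$ lies in a single coset of $N$.

Lemma 1 with $M_n=1$ now gives $H(\bar R_n\mid R',Y)=o(n)$. Therefore
$$H(\bar R_n\mid\xi)\le H(Y)+o(n)=wH(\mu)+o(n)=o(n).\qquad∎$$

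**Remark.** Over a global field one need not pass to $\Gamma/N$. Indeed, (5), (11) and Lemma 1 give $H(R_n\mid\xi)=o(n)$ directly. This is the counting argument of [BS].

## 6. Finitely generated groups

### A product formula controlling every absolute value

The following construction is a special case of Moriwaki's heights [M].

**Lemma 7.** *Every finitely generated field $K$ has a product formula with the following property. For each finitely generated subring $\mathcal A\subset K$ and each absolute value $v$ of $K$, there is $C$ such that*
$$\log^+|x|_v\le C\,(1+h(x))\qquad(x\in\mathcal A).$$

*Proof.* The field $K$ is a finite separable extension of the fraction field $F$ of a ring $O$, where $O=\mathbb Z[t_1,\dots,t_q]$ or $\mathbb F_p[t_1,\dots,t_q]$.

In characteristic $0$, let $\mathrm m(P)=\int_{\mathbb T^q}\log|P|$ be the logarithmic Mahler measure of $P\in O\setminus\{0\}$. Mahler's inequality says that the absolute values of the coefficients of $P$ sum to at most $2^{q\deg P}e^{\mathrm m(P)}$. Also $\mathrm m(P)\ge0$; see [BG, §1.6]. In characteristic $p$, put $\mathrm m(P)=0$.

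Take the following absolute values on $F$:

- $e^{-\operatorname{ord}_P}$ for each irreducible $P\in O$ up to units, with mass $\deg P+\mathrm m(P)$, which is at least $\log2$;
- $e^{\deg}$, with mass $1$;
- in characteristic $0$, the maps $x\mapsto|x(z)|$, for $z\in\mathbb T^q$ with algebraically independent coordinates, with Haar probability measure.

The product formula holds for units and irreducible elements of $O$, hence on $F^*$.

To pass to $K$, replace each non-archimedean $u$ by its extensions $u'$, multiplying the mass by $[K_{u'}:F_u]$. Replace each $z$ by the $[K:F]$ embeddings $K\to\mathbb C$ above it, enumerated measurably by ordering the images of a primitive element. The function $\log|x|$ is integrable, because the roots of the characteristic polynomials of $x^{\pm1}$ are bounded in terms of their coefficients. The product formula for $x$ is that for its norm $N_{K/F}(x)$.

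Each coefficient $c$ of the characteristic polynomial of $x$ over $F$ satisfies
$$h_F(c)\le h(x)+[K:F]\log2 .$$
There is a non-zero $Q\in O$ such that these coefficients lie in $O[1/Q]$ for all $x\in\mathcal A$: take a common denominator of the multiplication matrices of generators of $\mathcal A$.

Write a non-zero such coefficient as $c=P_1/P_2$ in lowest terms. Then
$$h_F(c)\ge\deg P_2+\mathrm m(P_2)+(\deg P_1-\deg P_2)^++(\mathrm m(P_1)-\mathrm m(P_2))^+ .$$
So $\deg P_1$ and $\mathrm m(P_1)$ are at most $h_F(c)$. Also $P_2$ is, up to a unit, a product of at most $h_F(c)/\log2$ irreducible factors of $Q$. Using Mahler's inequality in characteristic $0$, we obtain $\log^+|c|_v\le C'(1+h_F(c))$. Finally $|x|_v\le1+\sum_c|c|_v$, the sum being over the coefficients. ∎

We use this product formula in the proofs of Theorems A and B. Applying the lemma to matrix entries gives the following, for an integrable representation $V$ whose matrices have entries in a finitely generated ring:
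$$V\text{ neutral}\ \Longrightarrow\ s_v(V)=0\text{ for every absolute value }v\text{ of }K. \tag{12}$$

### Positive speed

We use the Tits alternative in the form that its proof provides ([T]; see also [A, §§2–3]):

*If $K$ is a finitely generated field and $\Delta\le GL_r(K)$ is finitely generated and not virtually solvable, then $K$ embeds in a local field $k$ such that $\Delta$ contains a non-abelian free group that is discrete in $GL_r(k)$.*

Discreteness holds because the generators play ping-pong on the projective space of an algebraic, hence continuous, representation over $k$. The next lemma is Guivarc'h's spectral radius argument [G].

**Lemma 8.** *Let $k$ be a local field, with absolute value $v$. Let $\mu$ be a countably supported measure on $G=GL_r(k)$ with $\mathbb E\ell_v(g_1)<\infty$. If $\Gamma$ contains a discrete non-abelian free group $F$, then $\lim\frac1n\ell_v(R_n)>0$.*

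*Proof.* Let $\pi$ be the left regular representation on $L^2(G)$. Its restriction to $F$ is a multiple of the regular representation of $F$. So $\pi$ has no almost invariant vectors for $\Gamma$.

Put $\mu'=\frac12(\delta_e+\mu)$. For a unit vector $f$,
$$\|\pi(\mu')f\|^2=1-\tfrac12\sum_{g,g'}\mu'(g)\mu'(g')\|\pi(g)f-\pi(g')f\|^2 .$$
Hence $\rho=\|\pi(\mu')\|<1$.

The set $B_T=\{\ell_v\le T\}$ has Haar measure $|B_T|\le e^{C(T+1)}$, and $B_TB_1\subset B_{T+1}$. Therefore
$$(\mu')^{*n}(B_T)\,|B_1|\le\langle\pi(\mu')^n1_{B_1},1_{B_{T+1}}\rangle\le\rho^n|B_1|^{1/2}|B_{T+1}|^{1/2}.$$
Taking $T=\varepsilon n$ with $\varepsilon$ small shows that the $\mu'$-walk has positive speed. Its speed is half that of the $\mu$-walk. ∎

### Proof of Theorem A

A finite first moment for a word metric implies $H(\mu)<\infty$, $\mathbb E\ell(g_1)<\infty$, and $\mathbb E\ell_v(g_1)<\infty$ for every $v$. So Theorem 6 applies.

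(1) By (12), $s_v(\Lambda)=0$ for every absolute value $v$. By (10) and Theorem 6(1), the group $N$ of Theorem A equals $\Gamma\cap\Lambda$. The martingale argument in the proof of Theorem 6 shows that every $\xi_v$ is an equivariant function of the projected walk. The subfamily indexed by $\mathcal M$ already realises the Poisson boundary of that walk. In positive characteristic, all but finitely many $\ell_v$ with $v\in\mathcal M$ vanish on $\Gamma$, and the corresponding flags are trivial.

The image of $\Gamma$ in $GL(\Lambda)$ has zero speed at every absolute value. By the Tits alternative and Lemma 8, it is virtually solvable. Since $N\subset\Lambda$, the kernel of $N\to GL(\Lambda)$ is central in $N$. So $N$ is virtually solvable.

(2) Let $N^\circ$ be the intersection of $N$ with the identity component of its Zariski closure over $\bar K$. It has finite index in $N$ and is normal in $\Gamma$. By the Lie–Kolchin theorem it is triangularisable. Its unipotent elements therefore form a normal subgroup of $\Gamma$ containing $[N^\circ,N^\circ]$. By hypothesis this subgroup is trivial.

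So $N^\circ$ is abelian, and $\bar K^d=\bigoplus_\chi V_\chi$ is the sum of its generalised weight spaces. The map $\gamma\mapsto(\chi(\gamma))_\chi$ is injective on $N^\circ$, since its kernel is unipotent.

The group $\Gamma$ permutes the spaces $V_\chi$. Let $\Gamma_0\supset N^\circ$ be the finite index subgroup preserving each of them. The homomorphism
$$\gamma\mapsto(\det\gamma|_{V_\chi})_\chi$$
maps $\Gamma_0$ onto a finitely generated abelian group. On $N^\circ$ it equals $(\chi^{\dim V_\chi})_\chi$, so its kernel there is finite. Since $\Gamma_0$ is undistorted in $\Gamma$, the number of elements of $N$ of word length at most $n$ in $\Gamma$ is bounded by a polynomial in $n$.

For a suitable $c$, the word length of $R_n$ is at most $cn$ with probability tending to $1$. The coset $R_nN$ contains polynomially many elements of length at most $cn$. Lemma 1 gives $H(R_n\mid\bar R_n)=o(n)$. Hence
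$$H(R_n\mid\xi)\le H(\bar R_n\mid\xi)+H(R_n\mid\bar R_n)=o(n).$$

For the two special cases, let $U$ be a unipotent normal subgroup of $\Gamma$. In each irreducible subrepresentation of $K^d$, the fixed space of $U$ is non-zero by Kolchin's theorem, and it is $\Gamma$-invariant. So $U=1$ if $\Gamma$ is completely reducible. Also $U$ is nilpotent, so if $U\neq1$ its centre is a non-trivial abelian normal subgroup of $\Gamma$. ∎

### Proof of Theorem B

Identify $(a,b)$ with $\begin{pmatrix}a&b\\0&1\end{pmatrix}$. The exponents at $v$ are $\phi_v$ and $0$. If $\phi_v=0$, the flag is trivial. If $\phi_v>0$, it is the fixed line $K_v(1,0)$.

If $\phi_v<0$, the terms $A_{k-1}b_k$ decay exponentially, so $Z_n$ converges to some $Z_\infty^v\in K_v$. Moreover $R_nx\to Z^v_\infty$ for every $x\in K_v$. This shows that the joint law of the $Z^v_\infty$ is the unique stationary measure. The vectors
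$$R_n^{-1}(Z^v_\infty,1)=(Z^v_\infty\circ\theta^n,1)$$
form a tight sequence, whereas vectors outside the line $\xi_v$ grow exponentially. So $\xi_v=K_v(Z^v_\infty,1)$. It therefore suffices to show that the flags realise the Poisson boundary.

Theorem 6 applies; let $N=\Gamma\cap\Lambda$. Conjugation acts on the line $KE_{12}$ by multiplication by $a$, so $s_v(KE_{12})=|\phi_v|$. By (12) and the drift hypothesis, $E_{12}\notin\Lambda$. Since $1\in\Lambda$, the group $N$ contains no non-trivial translation. Commutators are translations, so $[\Gamma,N]=1$.

If $N=1$, Theorem 6 gives the result. Otherwise, a non-trivial element of $N$ has a unique fixed point in $K$, and $\Gamma$ must fix that point. Then $\Gamma$ is abelian, its Poisson boundary is trivial, and the assertion holds trivially. ∎

### Proof of Corollary C

On $K=\mathbb Q(t_1,\dots,t_q)$, use the product formula consisting of $e^{\deg}$ with mass $1$, and $e^{-\operatorname{ord}_P}$ with mass $\deg P$ for each non-constant irreducible $P$. On $\Gamma$ all the $\ell_v$ vanish except $\ell_\infty$. So only $\xi_\infty$ can be non-trivial. Cramer's rule gives $\mathbb E\ell(g_1)<\infty$.

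The space $\Lambda$ contains the scalars and, by Zariski density, is invariant under $SL_d$. Hence $\Lambda=K\cdot1$ or $\Lambda=M_d(K)$.

Suppose $\Lambda=M_d(K)$. Conjugation by $g\in\Gamma$ has norm $\|g\|_\infty\|g^{-1}\|_\infty\ge e^{\ell_\infty(g)}$, so $\ell_\infty(R_n)=o(n)$. Reduce modulo $(2,t_2,\dots,t_q)$. Degrees do not increase, so we obtain a walk of zero speed whose support generates $SL_d(\mathbb F_2[t_1])$. This group is discrete in $GL_d(\mathbb F_2((1/t_1)))$ and contains a non-abelian free group, contradicting Lemma 8.

Thus $N\subset\{\pm1\}$. By Theorem 6, $H(R_n\mid\xi)\le\log2+o(n)$. ∎

## 7. Affine walks without moments

### Proof of Theorem D

We use the decomposition into good and bad blocks of [CFFT1, FS]. Put $Z^v_\infty=\lim Z_n$ in $K_v$ for $v\in\Sigma$, and let $\xi=(Z^v_\infty)_{v\in\Sigma}$. This family is equivariant.

Fix $\varepsilon>0$. Enlarge $S$ so that the sum in (c) is less than $\varepsilon$. Random walks of finite entropy on abelian groups have zero asymptotic entropy [KV]. So we can fix $t\ge1/\varepsilon$ with $H(A_t)\le\varepsilon t$.

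Let $n$ run over the multiples of $t$, and put $(\alpha_j,\beta_j)=R_{(j-1)t}^{-1}R_{jt}$. Since $H(\beta_1)<\infty$, there is a finite set $F\subset K$ with $H(\beta_11_{\{\beta_1\notin F\}})\le1$. The data
$$\mathcal D_n=\big(\alpha_j,\ \beta_j1_{\{\beta_j\notin F\}}\big)_{j\le n/t}$$
then have entropy at most $2\varepsilon n$.

Write $Z_n=Z_n^*+A_nu_n$, where
$$Z_n^*=\sum_{j\le n/t,\ \beta_j\notin F}A_{(j-1)t}\,\beta_j,\qquad u_n=\sum_{j\le n/t,\ \beta_j\in F}\frac{A_{(j-1)t}}{A_n}\,\beta_j .$$
Both $A_n$ and $Z_n^*$ are determined by $\mathcal D_n$. It remains to locate $u_n$. Put
$$z_v=(Z^v_\infty-Z_n^*)/A_n\quad\text{for }v\in\Sigma\cap S,\qquad z_v=0\quad\text{for all other }v.$$
These points are determined by $(\xi,\mathcal D_n)$.

For $v\in\Sigma\cap S$ we have $z_v-u_n=Z^v_\infty\circ\theta^n$, whose law does not depend on $n$.

For the other places, with $e_v=1$ for archimedean $v$ and $e_v=0$ otherwise,
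$$\log^+|u_n|_v\le e_v\log n+\max_{\beta\in F}\log^+|\beta|_v+M_n^v,\qquad M_n^v=\max_{0\le k\le n}\log|A_k/A_n|_v .$$
The weighted sum over $v$ of the first two terms is $O(\log n)$. There are two cases for the third.

- Let $v\in S\setminus\Sigma$. Reversing the increments shows that $M_n^v$ has the law of $\max_{0\le k\le n}(-\log|A_k|_v)$. By (b), $M_n^v/n\to0$ in probability.
- For the places outside $S$,
$$\sum_{v\notin S}\tau_vM_n^v\le\sum_{k\le n}\sum_{v\notin S}\tau_v\log^+|a_k^{-1}|_v .$$
By the law of large numbers, this is at most $\varepsilon n$ with probability tending to $1$.

So, with probability tending to $1$, $u_n$ belongs to
$$L_n=\Big\{u\in K:\ \sum_v\tau_v\log^+|u-z_v|_v\le2\varepsilon n\Big\}.$$
The difference of two elements of $L_n$ has height at most $4\varepsilon n+O(1)$. By (5), $\log|L_n|\le4C_K\varepsilon n+O(1)$. Lemma 1 gives
$$H(R_n\mid\xi)\le H(\mathcal D_n)+H(u_n\mid\xi,\mathcal D_n)\le(2+4C_K)\,\varepsilon n+o(n)$$
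along the multiples of $t$. The limit in Kaimanovich's criterion exists and $\varepsilon$ is arbitrary, so that limit is zero. ∎

### Two examples

Let $a_1=2^X$, where $X\ge1$ and $b_1$ are integers with any joint law of finite entropy. Then (a)–(c) hold with $\Sigma=\{2\}$. So $\mathbb Q_2$ with the limit law is the Poisson boundary, however heavy the tails of $X$ and $b_1$ are.

Finite entropy alone is not enough. Let $a_1=2$, and let $b_1$ equal $0$, $1$ or $2^{-M}$, each with probability $1/3$. Here $\mathbb P(M=j)$ is proportional to $j^{-2}$ for $j\ge1$, so the entropy is finite. Since $\mathbb EM=\infty$, the Borel–Cantelli lemma gives $|2^{k-1}b_k|_2\ge1$ infinitely often. At every other place, $|2^{k-1}b_k|_v\ge1$ whenever $b_k=1$. So $Z_n$ converges at no place.

On the other hand, given the times and values of the terms $b_k\notin\{0,1\}$, the sum $Z_n$ determines all the other $b_k$ with $k\le n$. Hence $H(R_n)\ge\frac23n\log2$, and the Poisson boundary is non-trivial.
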